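# The Gelfand spiral in three-dimensional domains without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the unit ball of $\mathbb R^3$, the solution curve of $-\Delta u=\lambda e^u$ spirals into a singular solution, so one value of $\lambda$ carries infinitely many solutions. We prove the same for an open dense set of smooth strictly star-shaped domains, and we describe all large solutions in these domains. The proof rests on an optimal regularity and compactness theory for stationary solutions in dimension three, with no Morrey, stability or symmetry assumption.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a smooth bounded domain. The Gelfand problem is
$$-\Delta u=\lambda e^u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\qquad\lambda>0.\tag{G}$$

A *stationary solution* of $-\Delta v=e^v$ is a distributional solution with $v\in H^1_{\rm loc}$, $e^v\in L^1_{\rm loc}$ and
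$$\operatorname{div}T=0,\qquad T=\big(\tfrac12|\nabla v|^2-e^v\big)I-\nabla v\otimes\nabla v .$$
Smooth solutions are stationary, and so is $v_*=\log(2/|x|^2)$.

A *solution of* (G) is a pair $(\lambda,u)$ such that $u\in H_0^1(\Omega)$ is bounded near $\partial\Omega$ and $v=u+\log\lambda$ is stationary. It is *classical* if $u$ is bounded, and *singular* otherwise.

### Previous results

In the unit ball, the classical solutions form a curve that oscillates infinitely often around $\lambda=2$ and converges to $-2\log|x|$ (Gelfand [G], Joseph–Lundgren [JL]). The Morse index increases by one at each turn (Nagasaki–Suzuki [NS]). Korman [K] gives short proofs and treats other self-similar equations. All these arguments reduce the problem to an ODE.

In general domains, Dancer [D] and Dancer–Farina [DF] showed that the Morse index becomes unbounded along the branch, which forces infinitely many turning or bifurcation points. This does not identify a limit of the branch, nor does it give infinitely many solutions for one $\lambda$. Solutions with an isolated singularity were constructed by perturbation in the ball by Rébaï [R], and near the ball in dimensions at least four by Dávila–Dupaigne [DD].

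For stationary solutions, Da Lio [DL] and Da Lio–Hyder [DH] proved that the singular set is $\mathcal H^1$-null. The same holds for the blow-up set of a bounded-energy sequence [DH]. Fu–Wang–Wang–Wu [FWWW] extended partial regularity to all dimensions. Discreteness of these sets and strong compactness were obtained in [DH] under the additional hypothesis $\int_{B_r}|\nabla v|^2\le Cr$ on all balls. Asymptotics under the hypothesis $|x|^2e^v\le C$ are due to Bidaut-Véron–Véron [BV].

### New results

The smooth domains that are strictly star-shaped about the origin are
$$\Omega_g=\{r\theta:\ \theta\in S^2,\ 0\le r<e^{g(\theta)}\},\qquad g\in C^\infty(S^2).$$

**Theorem 1.** *There is a set $\mathcal G\subset C^\infty(S^2)$, open in the $C^2$ topology, dense in the $C^\infty$ topology and containing $0$, such that the following holds in $\Omega_g$ for $g\in\mathcal G$.*

(a) *Problem* (G) *has finitely many singular solutions $(\lambda_j^*,u_j^*)$, $1\le j\le n$, with $n\ge1$. Each has exactly one singular point. For $g$ near $0$, $n=1$.*

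(b) *For some $s_0$, the classical solutions with $\|u\|_\infty\ge s_0$ form exactly $n$ disjoint smooth curves $(\lambda_j(s),u_j(s))$, parametrized by $s=\|u\|_\infty$. At least one belongs to the branch issuing from $(0,0)$. As $s\to\infty$, $u_j(s)\to u_j^*$ in $H^1_0$ and*
$$\lambda_j(s)=\lambda_j^*+A_je^{-s/4}\cos\Big(\frac{\sqrt7}{4}s+\vartheta_j\Big)+O(e^{-s/3}),\qquad A_j>0 .$$
*This expansion may be differentiated any number of times.*

(c) *On each curve, the linearized Dirichlet problem is degenerate exactly where $\lambda_j'(s)=0$. The Morse index increases by one at each such turn.*

*In particular,* (G) *has infinitely many classical solutions at $\lambda=\lambda_j^*$.*

Uniform convexity is a $C^2$-open condition, so the theorem covers generic uniformly convex domains. We do not claim infinite multiplicity for $g\notin\mathcal G$.

The next theorem needs no genericity. Let $U$ be the entire radial solution of $-\Delta U=e^U$ with $U(0)=0$; it is the generating solution of [K]. Put $U_\varepsilon(x)=U(x/\varepsilon)-2\log\varepsilon$ and $U_0=v_*$.

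**Theorem 2.**

(a) *The singular set of every stationary solution in dimension three is discrete. At each singular point $a$,*
$$v(x)=v_*(x-a)+O(|x-a|^{11/10}).$$

(b) *In any smooth bounded domain, an $H_0^1$-bounded sequence of solutions of* (G) *with $\|u_k\|_\infty\to\infty$ has a subsequence converging in $\mathbb R\times H_0^1$ to a singular solution. In $\Omega_g$ the $H^1_0$ bound is automatic. Every $\Omega_g$ has a singular solution that is a limit of classical ones.*

(c) *A smooth entire solution with $\liminf_{R\to\infty}R^{-1}\int_{B_R}|\nabla v|^2<\infty$ is a translate of some $U_\varepsilon$.*

Several techniques below are borrowed: cone splitting as in Federer's dimension reduction, Hedberg's maximal function argument, Simon's three-annulus argument, moving planes, matching in weighted spaces as in Mazzeo–Pacard, and transversality with respect to the domain as in Saut–Temam and Henry. The main new steps are Lemma 3, Proposition 5, the boundary estimate in Section 4, and identity (13).

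## 2. A regularity criterion

In Sections 2 and 3, "solution" means stationary solution. The rescaling $v_{x,r}(y)=v(x+ry)+2\log r$ preserves solutions. Let $\bar v(x,r)$ be the mean of $v$ on $\partial B_r(x)$. Define the scale-invariant functions of $(x,r)$
$$D=\frac1r\int_{B_r(x)}|\nabla v|^2,\qquad M=\frac1r\int_{B_r(x)}e^v,\qquad m=\bar v+2\log r,\qquad E=\tfrac12D-M+8\pi m .$$
They are continuous, and
$$r\partial_rm=2-\frac M{4\pi},\qquad m\le\log6.\tag1$$
For the inequality, note that $\bar v$ decreases in $r$. Jensen's inequality then gives $-\partial_r\bar v\ge re^{\bar v}/3$, so $e^{-\bar v}\ge r^2/6$.

Stationarity gives, for almost every $r$ and whenever $v$ is smooth near $\partial B_r$,
$$\int_{\partial B_r}T\nu=0,\qquad \int_{\partial B_r}T(\nu,\nu)=\tfrac12D-3M.\tag2$$
Hence $r\partial_r(\frac12D-M)=\int_{\partial B_r}v_\nu^2-2M$. Since $M=-r^{-1}\int_{\partial B_r}v_\nu$, we obtain the known monotonicity formula (compare [DH, FWWW])
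$$E(x,R)-E(x,r)=\int_{r<|y-x|<R}\frac{((y-x)\cdot\nabla v+2)^2}{|y-x|^3}\,dy.\tag3$$
These identities also express $E(x,r)$ through $v$ and $\nabla v$ on $\partial B_r(x)$ alone.

Write $P=x\cdot\nabla v+2$ and $\mathcal A=\{1<|x|<3\}$. Testing the equation with $\zeta(|x|)$, where $\zeta\in C_c^\infty(1,3)$, gives
$$\int\zeta(|x|)e^v=8\pi\int\zeta\,dr+O_\zeta(\|P\|_{L^2(\mathcal A)}).\tag4$$

The first lemma says that a solution cannot be almost homogeneous about two points. It requires no energy bound.

**Lemma 3.** *There is $\delta_1>0$ with the following property. If $v$ is a solution near $\bar B_{3s}(y)$, $0<s\le|y|$, and $\int_{B_{3s}(y)}P^2\le\delta_1s|y|^2$, then $E(y,3s)-E(y,s)\ge\delta_1$.*

*Proof.* Suppose the conclusion fails. Put $w=v_{y,s}$ and $\delta=\sqrt{\delta_1}$. Use cylindrical coordinates $x=(x',z)$, $\varrho=|x'|$, with the $z$-axis along $y$.

By (3), $x\cdot\nabla w+2=O(\delta)$ in $L^2(\mathcal A)$. Moreover
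$$w_z=\frac s{|y|}\big(P(y+sx)-(x\cdot\nabla w+2)\big).$$
So $w_z$ and $\varrho w_\varrho+2$ are $O(\delta)$ in $L^2(\mathcal A)$.

Fix $0\le\phi\in C_c^\infty(1,2)$ with $\int\phi=1$. Fix a smooth nonincreasing $\eta(\varrho)$, equal to $1$ near $0$ and supported in $[0,1)$. Testing the equation with $\phi(z)(2\eta+\varrho\eta')$ gives
$$\int\phi\,(2\eta+\varrho\eta')e^w=8\pi+O(\delta).$$
Testing $\operatorname{div}T=0$ with $\phi\eta\,(x',0)$ gives
$$\int\phi\,(2\eta+\varrho\eta')e^w=\int\Big[\phi\varrho\eta'\big(\tfrac12|\nabla w|^2-w_\varrho^2\big)+\phi\eta w_z^2-\phi'\eta\,\varrho w_\varrho w_z\Big].$$
Because $\eta'\le0$, the right side is at most
$$-\tfrac12\int\phi\varrho\eta'w_\varrho^2+O(\delta)=4\pi+O(\delta).$$
This is a contradiction for small $\delta$. ∎

**Lemma 4.** *If $E(x,r)\le0$, then $M(x,r/2)\le C+\frac12M(x,r)$, with $C$ universal.*

*Proof.* Take $x=0$, $r=1$, and put $\ell=2-m(0,1)\ge2-\log 6$. Integrating (1) over $[\frac12,1]$ gives $M(0,\frac12)\le C_1\ell$. We may therefore assume that $\ell$ is large and that $M(0,1)\le2C_1\ell$. Then $D(0,1)\le C\ell$.

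Let $h$ be the harmonic extension of $v|_{\partial B_1}$. On $B_{1/2}$ we have $h\le m(0,1)+C\sqrt\ell\le-\ell/2$. Also $v\ge h$, and
$$\int_{B_1}(v-h)e^v=\int_{B_1}|\nabla(v-h)|^2\le C\ell .$$
Thus $\int_{B_{1/2}\cap\{v>0\}}e^v\le C$, so $M(0,\frac12)\le C$. ∎

Iteration yields a universal $M_0$ with the following property. If $E(y,r)\le0$ for all $y$ in a compact set, then $M(y,s)\le M_0$ on that set for all sufficiently small $s$.

**Proposition 5.** *There is a universal $K$ such that $v$ is smooth near $x$ whenever $E(x,r)<-K$ for some $r$.*

*Proof.* Consider solutions near $\bar B_5$ satisfying
$$E(y,s)\le-K,\qquad M(y,s)\le M_0\qquad(|y|\le4,\ s\le1).\tag5$$
Let $f$ be one plus the Hardy–Littlewood maximal function of $e^v1_{B_4}$. It is universally bounded in weak $L^1(B_3)$.

*Step 1: a pointwise estimate.* Suppose $y\in B_3$ is a Lebesgue point of $v$ and
$$E(y,3s)-E(y,s)\ge c>0\qquad\text{for all }s\le1/100.\tag6$$
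Since $8\pi m\le E+M$, there is $\alpha=\alpha(c)\in(0,1)$ such that $e^{m(y,s)}\le Ce^{-K/8\pi}s^{2\alpha}$ for $s\le1$. By (1),
$$v(y)=\bar v(y,s)+\int_0^s\frac{M(y,t)}{4\pi t}\,dt\le m(y,s)-2\log s+\frac{s^2f(y)}6 .$$
Choosing $s=f(y)^{-1/2}$ gives
$$e^{v(y)}\le Ce^{-K/8\pi}f(y)^{1-\alpha}.\tag7$$

*Step 2: for large $K$, (5) implies $E(0,3)-E(0,1)\ge c'$ with a universal $c'>0$.* Call $y\in\mathcal A'=\{\frac32<|y|<\frac52\}$ *bad* if $\int_{B_{3s}(y)}P^2>\delta_1s$ for some $s\le1/100$. By Vitali's covering lemma and $M\le M_0$, the integral of $e^v$ over the bad points is at most $C\|P\|_{L^2(\mathcal A)}^2$.

At the other points, Lemma 3 gives (6) with $c=\delta_1$. Since $\int_{B_3}f^{1-\alpha}\le C$, estimate (7) yields
$$\int_{\mathcal A'}e^v\le C\|P\|^2_{L^2(\mathcal A)}+Ce^{-K/8\pi}.$$
For large $K$, comparison with (4) bounds $\|P\|_{L^2(\mathcal A)}$ from below. Now apply (3).

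*Step 3: conclusion.* Let $E(x,r)<-K$. By continuity, monotonicity and Lemma 4, $v_{y,s}$ satisfies (5) for all $y$ near $x$ and all small $s$. By Step 2, after rescaling around $x$, (6) holds at every $y\in B_3$. So $e^v\le Cf^{1-\alpha}$ almost everywhere in $B_3$.

This gives $e^v\in L^p_{\rm loc}(B_3)$ for some $p>1$. The maximal theorem improves any such $p$ to $p/(1-\alpha)$. Eventually $p>3/2$, and then $v$ is bounded and smooth. ∎

We take $K\ge34$. Call $(x,\varepsilon)$ a *core* in either of two cases:

- $x$ is singular and $\varepsilon=0$;
- $v$ is smooth near $\bar B_\varepsilon(x)$, $\varepsilon=e^{-v(x)/2}$, and $v\le v(x)+\log4$ in that ball.

In the second case $M(x,\varepsilon)\le16\pi/3$ and $m(x,\varepsilon)\ge-2/3$. Thus every core satisfies
$$E(x,r)\ge-K\qquad(r>\varepsilon).\tag8$$

Cores are found by *point selection*. Suppose $v$ is smooth near $\bar B_r(z)$ and $re^{v(z)/2}\ge2R\ge2$. Let $x$ maximize $(r-|x-z|)e^{v(x)/2}$. Then $(x,\varepsilon)$ is a core, with $\varepsilon\le e^{-v(z)/2}$ and $v_{x,\varepsilon}\le\log4$ on $B_R$.

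Call $y$ a *blow-up point* of $(v_k)$ if $\sup_{B_r(y)}v_k\to\infty$ for every $r>0$. By point selection, a subsequence then has cores $(y_k,\varepsilon_k)\to(y,0)$.

## 3. Blow-up is isolated and radial

We write $E_k$ for the function $E$ associated with $v_k$.

**Lemma 6.** *Let $v_k$ be solutions in $B_{2R_k}$, with $R_k\to\infty$. Suppose $E_k(y,1)\le\Lambda$ for $|y|\le R_k$, and $E_k(0,R_k)-E_k(0,1/R_k)\to0$. Then $v_k\to v_*$ in $C^\infty_{\rm loc}(\mathbb R^3\setminus\{0\})$, and $E_k(0,1)\to8\pi\log2$.*

*Proof.* By (3), $P_k\to0$ in $L^2_{\rm loc}(\mathbb R^3\setminus\{0\})$. Suppose a subsequence has cores $(y_k,\varepsilon_k)\to(y,0)$ with $y\ne0$. For each fixed small $s$, Lemma 3 gives $E_k(y_k,3s)-E_k(y_k,s)\ge\delta_1$ for large $k$. Summing over $N$ triadic scales and using (8) gives $N\delta_1\le\Lambda+K$ for every $N$, which is absurd.

So $v_k$ is eventually bounded above on each compact set avoiding the origin. By (4), no subsequence tends locally uniformly to $-\infty$. By Harnack's inequality, a subsequence converges smoothly to $-2\log r+w(\theta)$, where $-\Delta_{S^2}w=e^w-2$.

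The metric $\frac12e^wg_{S^2}$ has curvature one, so it is a Möbius pullback of $g_{S^2}$. That is,
$$e^w=2\big(\sqrt{1+|b|^2}+b\cdot\theta\big)^{-2}\qquad\text{for some }b\in\mathbb R^3 .$$
We have $\int\nabla w=2\int w\theta=\int e^w\theta$. The first identity in (2) therefore becomes
$$0=\int_{S^2}\big(\tfrac12|\nabla w|^2+e^w\big)\theta=2\int_{S^2}\frac{1+|b|^2-(b\cdot\theta)^2}{(\sqrt{1+|b|^2}+b\cdot\theta)^2}\,\theta .$$
If $b\neq0$, pairing $\theta$ with $-\theta$ shows that the component along $b$ is negative. Hence $b=0$. Finally, $E_k(0,1)$ converges because it depends only on data on the unit sphere. ∎

**Lemma 7.** *There is a universal $\beta\in(0,\frac12)$ with the following properties. If $v$ is a solution near $0$ and $v-v_*\to0$ at $0$, then $v-v_*=O(|x|^\beta)$. If $v$ is entire and $v-v_*\to0$ at infinity, then $v-v_*=O(|x|^{-\beta})$.*

*Proof.* Put $\psi(t,\theta)=(v-v_*)(e^t\theta)$. Then
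$$\psi_{tt}+\psi_t+\Delta_{S^2}\psi+2(e^\psi-1)=0.$$
The linearization of the first identity in (2) is $\int_{S^2}(\psi_t+\psi)\theta=0$.

We claim that there are universal $L\ge2$ and $\eta>0$ such that $S:=\sup_{|t-t_0|\le L}|\psi|\le\eta$ implies $|\psi(t_0,\cdot)|\le S/2$. If not, translate a sequence of counterexamples with $L\to\infty$ and $\eta\to0$, and divide by $S$. The limit is a bounded nonzero solution on $\mathbb R\times S^2$ of the linearized equation and of the linearized constraint.

On spherical harmonics of degree $l$, the exponents $\mu$ of the linearized equation satisfy $\mu^2+\mu+2=l(l+1)$. So its only bounded solutions are $b\cdot\theta$, and the constraint forces $b=0$. This proves the claim. Iterating it proves the lemma. ∎

**Lemma 8.** *A smooth entire solution with $\sup_{y,r}E(y,r)<\infty$ is a translate of some $U_\varepsilon$.*

*Proof.* Apply Lemma 6 to $v_{0,r}$ as $r\to\infty$, and then Lemma 7. This gives $v=v_*+O(|x|^{-\beta})$.

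Fix a unit vector $e$. Let $\Theta>0$ be the first Dirichlet eigenfunction of a spherical cap slightly larger than $\{\theta\cdot e>0\}$. Its eigenvalue is close to $2$. Hence $\Gamma=|x|^{-\beta/2}\Theta$ satisfies $-\Delta\Gamma=c|x|^{-2}\Gamma$ with $c>2$, and $\Gamma\asymp|x|^{-\beta/2}$ on $\{x\cdot e\ge0\}$.

On $H_\mu=\{x\cdot e>\mu\}$ put $z_\mu=v-v^\mu$, where $v^\mu$ is the reflection of $v$ in $\partial H_\mu$. Then $-\Delta z_\mu\le e^vz_\mu$ and $z_\mu=O(|x|^{-\beta})$. If $z_\mu$ is positive somewhere, then $z_\mu/\Gamma(\cdot-\mu e)$ has a positive interior maximum at some $x_\mu$. At that point,
$$|x_\mu-\mu e|^2e^{v(x_\mu)}\ge c>2 .$$
Since $|x|^2e^v\to2$, this is impossible for large $\mu$. It also confines $x_\mu$ to a bounded set when $\mu$ is bounded.

Let $\mu_0$ be the least number such that $z_\mu\le0$ for all $\mu\ge\mu_0$. It is finite because $v\to-\infty$ at infinity. Suppose $z_{\mu_0}\not\equiv0$. Then $z_{\mu_0}<0$ in $H_{\mu_0}$, and $\partial_ez_{\mu_0}<0$ on $\partial H_{\mu_0}$ by Hopf's lemma. A limit point of the $x_\mu$ as $\mu\uparrow\mu_0$ contradicts one of these inequalities.

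So $v$ is symmetric about $\partial H_{\mu_0}$ and, by Hopf's lemma, strictly decreasing in the direction $e$ beyond it. All these planes contain the maximum point of $v$. Thus $v$ is radial. ∎

Since $E\le\frac12D+8\pi\log6$ and $E$ is monotone, this proves **Theorem 2(c)**.

**Proposition 9.** *Let $v_k$ be solutions with bounded Dirichlet energy near a blow-up point $x_0$. Along a subsequence there are cores $(a_k,\varepsilon_k)\to(x_0,0)$ such that*
$$\lim_{r\to0}\ \limsup_{k\to\infty}\ \|v_k-U_{\varepsilon_k}(\cdot-a_k)\|_{L^\infty(B_r(a_k))}=0.\tag9$$
*If $\varepsilon_k>0$, then also $\nabla v_k(a_k)=0$.*

*Proof.* We have $E_k(y,r)\le\Lambda$ for $y$ near $x_0$ and $r\le r_0$.

If a subsequence has singular points tending to $x_0$, take them as $a_k$ and put $\varepsilon_k=0$. Otherwise, point selection and Harnack's inequality give rescalings converging to a smooth entire solution with $E\le\Lambda$. By Lemma 8 the limit is radial, and it has a nondegenerate maximum. Recentre at the nearby maximum $a_k$ of $v_k$, and put $\varepsilon_k=e^{-v_k(a_k)/2}$. Then $(v_k)_{a_k,\varepsilon_k}\to U$ locally smoothly.

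In either case, $E_k(a_k,\cdot)$ is monotone on $(\varepsilon_k,r_0)$ with values in $[-K,\Lambda]$. Let $r_k\to0$ with $\varepsilon_k/r_k\to0$. By the pigeonhole principle, there are $r_k'\in(\varepsilon_k,r_k)$ and $r_k''\in(r_k,r_0)$ at which the rescalings about $a_k$ satisfy the hypotheses of Lemma 6. Monotonicity then forces $E_k(a_k,r_k)\to8\pi\log2$.

This holds for every such sequence $r_k$. In particular it holds for $r_kR_k^{\pm1}$ when $R_k\to\infty$ slowly. Lemma 6 now gives $(v_k)_{a_k,r_k}\to v_*$ away from the origin.

The functions $U_{\varepsilon_k}$ have the same limits as $v_k(a_k+\cdot)$, both at scale $\varepsilon_k$ and at all these intermediate scales. A sequence of points violating (9) is therefore impossible. ∎

Apply this argument to a constant sequence, with $a_k=a$ a singular point. Together with Lemma 7, it shows that $a$ is isolated and that $v-v_*(\cdot-a)=O(|x-a|^\beta)$. Lemma 12 will improve the exponent.

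## 4. Compactness for the Dirichlet problem

A solution of (G) has finitely many singular points. It is positive, and $\int|\nabla u|^2=\lambda\int ue^u$. Testing with the first Dirichlet eigenfunction and using $e^u\ge eu$ gives $\lambda\le\lambda_1(\Omega)/e$.

The tensor $\tilde T=T+\lambda I$ satisfies
$$\int_\Omega\tilde T:DX=-\frac12\int_{\partial\Omega}u_\nu^2\,X\cdot\nu\qquad\text{for Lipschitz }X.\tag{10}$$
In $\Omega_g$, the choice $X=x$ gives
$$\tfrac12\int|\nabla u|^2\le3\lambda\int(e^u-1)\le\tfrac14\lambda\int ue^u+C.$$
So the Dirichlet energy is bounded, locally uniformly for $g$ in the $C^2$ topology.

**Proposition 10.** *Let smooth domains $\Omega_k$ converge in $C^2$ to a smooth bounded $\Omega$. Let $(\lambda_k,u_k)$ solve* (G) *in $\Omega_k$, with bounded Dirichlet energy and $\|u_k\|_\infty\to\infty$ (the value $\infty$ is allowed). Extend $u_k$ by zero. Then a subsequence converges in $\mathbb R\times H^1(\mathbb R^3)$ to a singular solution in $\Omega$. The $u_k$ are uniformly bounded near the boundary, they converge locally smoothly away from the singular points, and* (9) *holds at each singular point.*

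*Proof.* Choosing $X=\nu$ on the boundary in (10) gives $\int_{\partial\Omega_k}(u_k)_\nu^2\le C$.

We first exclude blow-up near the boundary, dropping the index $k$. Let $d=\operatorname{dist}(x,\partial\Omega)$ be small, let $r=d/2$, and let $\bar u$ be the mean of $u$ on $\partial B_r(x)$.

Since $u$ is positive and superharmonic, $u\ge c\bar u$ on $B_{d/4}(x)$. The rescaled Hopf lemma gives $|u_\nu|\ge c\bar u/d$ on $\partial\Omega\cap B_{2d}(x)$. This set has area at least $cd^2$, so $\bar u\le C$.

The zero extension of $u$ is the Newtonian potential of $\lambda e^u1_\Omega\,dy-|u_\nu|\,dS$. Averaging over $\partial B_r(x)$ and using Cauchy–Schwarz,
$$I:=\int_\Omega\frac{\lambda e^u\,dy}{\max(|y-x|,r)}=4\pi\bar u+\int_{\partial\Omega}\frac{|u_\nu|}{|y-x|}\le C\sqrt{\log(1/d)} .$$

Now take $X=(y-x)/\max(|y-x|,r)$ in (10). Outside $B_r(x)$ we have $\tilde T:DX\ge-2\lambda e^u/|y-x|$. Hence $\frac12D(x,r)\le3I+C$. Since $m(x,r)\le C+2\log d$, we obtain
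$$E(x,d/2)\le C\sqrt{\log(1/d)}-16\pi\log(1/d)<-K$$
in a fixed collar of the boundary.

By (8), this collar contains no singular point and no core with $\varepsilon<d/2$. Point selection then gives $d^2e^v\le C$ in a smaller collar. Combined with $\bar u\le C$, this gives $u\le C$ near the boundary.

Next, pass to a subsequence along which $\sup_Bv_k$ converges in $[-\infty,\infty]$ for every rational ball $B\Subset\Omega$. The blow-up set $S$ is compact. It is nonempty, since otherwise $\Delta u_k$, and hence $u_k$, would be bounded. By Proposition 9 it is finite.

By (9), $v_k$ is bounded on a small annulus around a point of $S$. Since $u_k$ is bounded in $L^2$, $\log\lambda_k$ is bounded. Elliptic estimates give convergence away from $S$. Near $S$, (9) and rescaled gradient estimates give
$$|\nabla v_k|^2+e^{v_k}\le C|x-a_k|^{-2}.$$
So $\nabla v_k$ converges in $L^2$ and $e^{v_k}$ converges in $L^1$. The limit is stationary, and its singular set is $S$. ∎

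By the Leray–Schauder–Rabinowitz continuation theorem [Ra], the component of classical solutions issuing from $(0,0)$ is unbounded in $\mathbb R\times C(\bar\Omega)$. Since $\lambda$ is bounded, $\|u\|_\infty$ is unbounded on it. This completes the proof of **Theorem 2(b)**.

## 5. A local model, uniform in $\varepsilon$

Set $\gamma=\frac{11}{10}$, $\omega=\frac{\sqrt7}2$ and $\sigma=\frac12+i\omega$. Let $q(t)=r^2e^{U}$ at $r=|x|=e^t$.

The function $U(rx)-U|_{\partial B_r}$ solves (G) in the unit ball with $\lambda=q(t)$. Hence $q\le\pi^2/e$, and
$$6-q-\gamma(\gamma+1)>\tfrac1{20}.\tag{11}$$

The function $\psi=\log(q/2)$ is a nonzero solution of the damped oscillator $\psi''+\psi'+2(e^\psi-1)=0$. It converges to the focus at $0$, so $\psi=\operatorname{Re}(c_0e^{-\sigma t})+O(e^{-t})$ with $c_0\ne0$. Consequently, for all $r,\varepsilon>0$,
$$r^2(e^{U_\varepsilon}-e^{v_*})=2\operatorname{Re}\big(c_0(\varepsilon/r)^\sigma\big)+O(\varepsilon/r),\qquad r^2|e^{U_\varepsilon}-e^{v_*}|\le C(\varepsilon/r)^{1/2}.\tag{12}$$

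Let $X_p$ be the space of continuous functions on $\bar B_1\setminus\{0\}$ with finite norm $\|\phi\|_p=\sup|x|^{-p}|\phi|$. Let $\Pi$ be the projection onto spherical harmonics of degree at least $2$, and put $Y=\Pi C(S^2)$.

**Lemma 11.** *Suppose either $\varepsilon\ge0$ and $p=\gamma$, or $\varepsilon=0$ and $0<p\le\gamma$. For $f\in X_{p-2}$ and $h\in Y$, there is a unique $\phi\in X_p$ with*
$$\Delta\phi+e^{U_\varepsilon}\phi=f\ \text{ in }B_1\setminus\{0\},\qquad\Pi\phi|_{S^2}=h .$$
*Moreover $\|\phi\|_p\le C_p(\|f\|_{p-2}+\|h\|_Y)$, with $C_p$ independent of $\varepsilon$.*

*Proof.* With $t=\log r\le0$, the equation is
$$\phi_{tt}+\phi_t+\Delta_{S^2}\phi+q_\varepsilon\phi=r^2f,$$
where $q_\varepsilon=q(\cdot-\log\varepsilon)$ and $q_0=2$.

In degrees $0$ and $1$ this is an ODE. For $\varepsilon=0$ its forward propagator is bounded. For $\varepsilon>0$, its propagator from $s$ to $t\ge s$ is at most $Ce^{t-s}$, uniformly in $\varepsilon$. Indeed, this holds for the constant coefficients $0$ and $2$, and Gronwall's inequality applies because $q-2\cdot1_{t>0}\in L^1(\mathbb R)$. Integration from $-\infty$ thus gives the unique solution that is $O(e^{pt})$, with the required bound.

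For the remaining degrees, $y(t)=\|\Pi\phi(t,\cdot)\|_{L^2}$ satisfies, weakly,
$$y''+y'-(6-q_\varepsilon)y\ge-C\|f\|_{p-2}e^{pt}.$$
By (11), a multiple of $e^{pt}$ is a barrier. This gives uniqueness and the $L^2$ estimate. Existence follows by solving the coercive Dirichlet problems in the range of $\Pi$ on $[-L,0]\times S^2$, first for smooth $h$, and letting $L\to\infty$. Local maximum estimates give the pointwise bound. ∎

The lemma persists when the potential is changed by a term that is small in $X_{-2}$.

**Lemma 12.** *There is $\delta_2>0$ such that, for all $\varepsilon\ge0$ and all $h$ in a fixed small ball of $Y$, there is a stationary solution $V(\varepsilon,h)=U_\varepsilon+\phi$ in $B_1$ with $\Pi V|_{S^2}=h$ and $\|\phi\|_\gamma\le C\|h\|_Y$. It is smooth if $\varepsilon>0$, and it has the following properties.*

(i) *It is the only solution with $\Pi V|_{S^2}=h$, $|\phi|\le\delta_2$ and $\phi\in X_\gamma$. If $\varepsilon=0$, one may replace $X_\gamma$ here by $X_\beta$.*

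(ii) *The function $\phi\in X_\gamma$ depends smoothly on $(\log\varepsilon,h)$ for $\varepsilon>0$, and on $h$ for $\varepsilon=0$. Each derivative is uniformly bounded.*

(iii) *Locally uniformly on $\bar B_1\setminus\{0\}$, and uniformly in $h$,*
$$V(\varepsilon,h)=V(0,h)+\operatorname{Re}\big[c_0\varepsilon^\sigma\big(r^{-\sigma}+\phi_1(h)\big)\big]+O(\varepsilon),$$
*where the complex function $\phi_1(h)\in X_{\gamma-1/2}$ depends smoothly on $h$.*

*Proof.* We must solve
$$\Delta\phi+e^{U_\varepsilon}\phi=-e^{U_\varepsilon}(e^\phi-1-\phi).$$
Lemma 11 and the implicit function theorem give existence and (ii), because $q$ and all its derivatives are bounded. If $\varepsilon>0$, the origin is removable. If $\varepsilon=0$, the flux of $T$ through small spheres tends to zero, so $V$ is stationary.

The difference of two solutions as in (i) solves a homogeneous linear equation with potential $e^{U_\varepsilon}(1+O(\delta_2))$. It therefore vanishes.

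For (iii), let $\phi_0=V(0,h)-v_*$ and $d=\phi-\phi_0$. Then
$$\Delta d+e^{v_*+\phi_0}(e^d-1)=-(e^{U_\varepsilon}-e^{v_*})(e^\phi-1).$$
By (12) and Lemma 11 for the potential $e^{v_*}$, we get $\|d\|_{\gamma-1/2}\le C\varepsilon^{1/2}$. Define $\phi_1\in X_{\gamma-1/2}$ by
$$(\Delta+e^{v_*+\phi_0})\phi_1=-e^{v_*}r^{-\sigma}(e^{\phi_0}-1),\qquad\Pi\phi_1|_{S^2}=0 .$$
By (12), the remainder $R=d-\operatorname{Re}(c_0\varepsilon^\sigma\phi_1)$ satisfies
$$r^2|(\Delta+e^{v_*+\phi_0})R|\le C\big(d^2+(\varepsilon/r)^{1/2}|d|+\varepsilon r^{\gamma-1}\big)\le C\varepsilon r^{\gamma-1}.$$
Since $\gamma-1>0$, Lemma 11 gives $\|R\|_{\gamma-1}\le C\varepsilon$. ∎

By (i), a sufficiently small rescaling of any stationary solution at a singular point equals some $V(0,h)$. This completes the proof of **Theorem 2(a)**.

## 6. Singular solutions in generic domains

### The matching map

Fix a singular solution $v^0$ in $\Omega=\Omega_{g_0}$, with singular points $a_1^0,\dots,a_N^0$. Choose $\rho$ so small that the balls $\bar B_{3\rho}(a_i^0)\subset\Omega$ are disjoint and that $v^0-v_*(\cdot-a_i^0)$ is small enough on them for Lemma 12. Put $B^i=B_\rho(a_i^0)$.

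For $(a,g)$ near $(a^0,g_0)$, define a diffeomorphism $\Phi:\Omega\to\Omega_g$ by
$$\Phi(x)=x+\sum_i\chi_i(x)(a_i-a_i^0)+\chi_0(x)\big(e^{(g-g_0)(x/|x|)}-1\big)x .$$
Here $\chi_i$ is supported in $B_{3\rho}(a_i^0)$ and equals $1$ on $B_{2\rho}(a_i^0)$. The cutoff $\chi_0$ equals $1$ near $\partial\Omega$ and is supported in a thin collar. Let $\Delta_\Phi$ be the pulled-back Laplacian. Fix one more cutoff $\chi$, vanishing near each $a_i^0$ and equal to $1$ outside the balls $B_{\rho/2}(a_i^0)$.

The unknown is $z=(f,a)$ in the separable Banach space
$$Z=\{f\in W^{2,4}(\Omega):f\text{ is constant on }\partial\Omega\}\times\mathbb R^{3N}.$$
For $\varepsilon\in[0,\infty)^N$, set
$$h_i=\Pi f(a_i^0+\rho\,\cdot)|_{S^2},\qquad V_i=V(\varepsilon_i,h_i)\Big(\frac{\cdot-a_i^0}\rho\Big)-2\log\rho .$$
For $z$ near $z^0=(\chi v^0,a^0)$, define $F(z,\varepsilon,g)\in L^4(\Omega)\times\mathbb R^{4N}$ by
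$$F=\left(\begin{cases}\Delta_\Phi f+e^f&\text{outside }\bigcup B^i\\ \Delta(f-\chi V_i)&\text{in }B^i\end{cases}\ ,\quad\big((1-\Pi)(f-V_i)|_{\partial B^i}\big)_{i}\right).$$
By Lemma 12 and interior gradient estimates, $F$ is smooth in $(z,g)\in Z\times C^2(S^2)$.

If $F=0$, then $f-\chi V_i$ is harmonic in $B^i$ with zero boundary values, so it vanishes. Glue the $V_i$ inside the balls to $f$ outside, and compose with $\Phi^{-1}$. This gives a solution $v=u+\log\lambda$ of (G) in $\Omega_g$, with $\log\lambda=f|_{\partial\Omega}$. It is singular exactly at those $a_i$ for which $\varepsilon_i=0$.

Conversely:

> **(R)** Every solution for which $(g,\lambda,u)$ is sufficiently close to the given one in $C^2\times\mathbb R\times H^1(\mathbb R^3)$ arises from a zero of $F$ in any prescribed neighbourhood of $(z^0,0,g_0)$.

Indeed, consider a convergent sequence of solutions. By Proposition 10, along a subsequence, $v_k-U_{\varepsilon_k}(\cdot-a_k)$ is uniformly small on each ball $B_\rho(a_k)$. It is $O(|x-a_k|^2)$ if $\varepsilon_k>0$, and $O(|x-a_k|^\gamma)$ otherwise. So Lemma 12(i) applies, with parameter $\varepsilon_k/\rho$. Elliptic estimates give $\chi\,(v_k\circ\Phi_k)\to\chi v^0$ in $W^{2,4}$.

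The operator $D_zF$ is a compact perturbation of $(\dot f,\dot a)\mapsto(\Delta_\Phi\dot f,0)$, since $W^{2,4}$ embeds compactly in $C(\bar\Omega)$. Hence it is Fredholm, with
$$\operatorname{ind}D_zF=1+3N-4N=1-N .$$

Suppose $N=1$. At a zero of $F$, differentiating the gluing construction identifies $\ker D_zF$ with the space of pairs $(\xi,b)$, where $b=\dot a$, such that
$$(\Delta+e^v)\xi=0\ \text{ in }\Omega_g\setminus\{a\},\quad \xi|_{\partial\Omega_g}\text{ is constant},\quad \xi+b\cdot\nabla v=O(|x-a|^\gamma).\tag{J}$$
Every such pair arises in this way. Indeed, by Lemma 11 the rescaled function $\xi+b\cdot\nabla v$ equals $D_hV\,\dot h$, where $\dot h$ is the projection of its trace.

Call a singular solution *nondegenerate* if it has one singular point and (J) has only the zero solution. Equivalently, $N=1$ and $D_zF$ is invertible. **Let $\mathcal G$ be the set of $g$ for which all singular solutions in $\Omega_g$ are nondegenerate.**

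For $g\in\mathcal G$, the singular solutions are isolated by (R) and the inverse function theorem. They are therefore finite in number, by Proposition 10. The same facts and the implicit function theorem show that $\mathcal G$ is $C^2$-open and that their number is locally constant.

### Density

**Lemma 13.** *The derivative of $F$ in $(z,g)$ at $(z^0,0,g_0)$ is onto, even if $g$ varies only in a suitable finite-dimensional space of smooth directions.*

*Proof.* The range of $D_zF$ is closed and has finite codimension. So it suffices to show that a functional $(\psi,\eta)\in L^{4/3}\times\mathbb R^{4N}$ annihilating all variations is zero.

Take $\dot f$ vanishing on the balls $B^i$ and on $\partial\Omega$. This shows that $\psi$ is a very weak solution of $(\Delta+e^{v^0})\psi=0$ outside the balls, with zero data on $\partial\Omega$. It is therefore smooth up to $\partial\Omega$.

A variation $\dot g$ contributes $-(\Delta+e^{v^0})(\chi_0\,\dot g\,x\cdot\nabla v^0)$. Integrating by parts,
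$$\int_{\partial\Omega}\psi_\nu\,v^0_\nu\,(x\cdot\nu)\,\dot g=0\qquad\text{for all smooth }\dot g .$$
Since $v^0_\nu<0$ and $x\cdot\nu>0$, we get $\psi_\nu=0$. By unique continuation, $\psi=0$ outside the balls.

Now take $\dot f$ with zero trace on each $\partial B^i$. Then $\dot h_i=0$, while $\Delta\dot f$ is arbitrary in $B^i$. So $\psi=0$ there too. Finally, taking $\dot f$ affine on each $B^i$ gives $\eta=0$. ∎

Fix any $g_0$. Let $N$ be the largest number of singular points of a solution in $\Omega_{g_0}$. By (9), singular points cannot merge in a limit. Proposition 10 therefore shows the following:

- $N$ is finite, and the solutions with exactly $N$ singular points form a compact set $\mathcal K$;
- for $g$ near $g_0$, no solution has more than $N$ singular points, and those with exactly $N$ are close to $\mathcal K$.

Cover $\mathcal K$ by finitely many neighbourhoods as in (R), on which the surjectivity in Lemma 13 persists. Let $W$ be the sum of the corresponding finite-dimensional spaces.

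In each neighbourhood, the set $\{F(z,0,g)=0,\ g\in g_0+W\}$ is a smooth finite-dimensional manifold. By Sard's theorem, the projections of these manifolds to $g_0+W$ have common regular values $g$ arbitrarily close to $g_0$. For such $g$, $D_zF$ is onto at every solution with $N$ singular points.

If $N\ge2$, the index is negative, so $\Omega_g$ has no such solution. We have then lowered $N$, and we repeat the argument. If $N=1$, the index is zero, so $g\in\mathcal G$. After finitely many arbitrarily small smooth perturbations we reach $\mathcal G$. Thus $\mathcal G$ is dense.

### The ball

Let $u$ be a singular solution in $B_1$. For a unit vector $e$, put $\mu_0=\max(0,\max_ia_i\cdot e)$.

For $\mu>\mu_0$, $u$ is bounded in the cap $\{x\cdot e>\mu\}$. There $-\Delta(u-u^\mu)\le\lambda e^u(u-u^\mu)$, and $(u-u^\mu)^+\in H_0^1$. The moving plane method [BN] therefore gives $u\le u^{\mu_0}$ in the cap at $\mu_0$.

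Suppose $\mu_0=a_i\cdot e>0$. Then $u^{\mu_0}-u$ is superharmonic and positive in that cap. By Hopf's barrier it is at least $ct$ at $a_i+te$ for small $t>0$. By Theorem 2(a) it is $O(t^\gamma)$ there, a contradiction.

Thus $\mu_0=0$ for every $e$, and $u$ is radial and singular only at $0$. Lemma 12(i) with $h=0$ gives $v=v_*$ near $0$, and hence everywhere.

For $v=v_*$, the last condition in (J) and Lemma 11 show that the part of $\xi$ of degree at most one is $2b\cdot\theta/r$. The boundary condition forces $b=0$ and $\xi|_{S^2}=0$. Then $\xi=0$ by Lemma 11. So $0\in\mathcal G$, with $n=1$. This proves **Theorem 1(a)**.

## 7. The spiral

Let $g\in\mathcal G$. Centre the matching map at one of the singular solutions $v^0$, with singular point $a^0$.

By Lemma 12(iii), $F$ is continuous at $\varepsilon=0$. So is $D_zF$, by interpolation with the uniform bounds in Lemma 12(ii). The implicit function theorem gives a unique zero $z(\varepsilon)$ near $z^0$ for each small $\varepsilon\ge0$, and $z(\varepsilon)-z^0=O(\varepsilon^{1/2})$.

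Put $t=\log\varepsilon$. Taylor's formula and Lemma 12(iii) give
$$z=z^0+\operatorname{Re}(e^{\sigma t}z_1)+O(e^t),\qquad z_1\in Z\otimes\mathbb C .$$
All $t$-derivatives of $z$ are bounded, by Lemma 12(ii). By interpolation on unit intervals, each derivative of the remainder is $O(e^{3t/4})$.

The corresponding classical solutions satisfy
$$v=v^0+\operatorname{Re}(e^{\sigma t}J)+O(e^t)$$
in $C^1$ on compact subsets of $\bar\Omega\setminus\{a^0\}$. The complex function $J$ solves $(\Delta+e^{v^0})J=0$ away from $a^0$, and it equals a constant $\tau_1$ on $\partial\Omega$.

Use polar coordinates about $a^0$, and let $b\in\mathbb C^3$ be the $a$-component of $z_1$. Lemma 12 gives
$$J=\kappa r^{-\sigma}-b\cdot\nabla v^0+O(r^{3/5})=\kappa r^{-\sigma}+\frac{2b\cdot\theta}r+O(r^{1/10}),\qquad\kappa=c_0\rho^\sigma\ne0 .$$
By rescaled elliptic estimates, the last remainder has gradient $O(r^{-9/10})$.

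Put $Q_1=\int_{\partial\Omega}J_\nu$. Green's formula for $J$ and $\bar J$ gives
$$\operatorname{Im}(\bar\tau_1Q_1)=\lim_{r\to0}\operatorname{Im}\int_{\partial B_r(a^0)}\bar J\,\partial_rJ=-4\pi\omega|\kappa|^2<0.\tag{13}$$
In this computation, the term quadratic in $b$ is real, the cross terms between $b\cdot\theta$ and $r^{-\sigma}$ integrate to zero, and the remainder terms vanish in the limit.

In particular $\tau_1\ne0$, so the oscillation at the singularity reaches the parameter $\lambda$. With $\tau=\log\lambda$ and $Q=\int_{\partial\Omega}v_\nu$, we have differentiable expansions
$$\tau=\tau_0+\operatorname{Re}(\tau_1e^{\sigma t})+O(e^{3t/4}),\qquad Q=Q_0+\operatorname{Re}(Q_1e^{\sigma t})+O(e^{3t/4}).\tag{14}$$

**Proof of Theorem 1(b).** We have $v-U_{\rho\varepsilon}(\cdot-a)=O(|x-a|^\gamma)$ uniformly near $a=a(\varepsilon)$. Hence $v_{a,\rho\varepsilon}\to U$ locally smoothly, and $\nabla v(a)=0$. For small $\varepsilon$, the point $a$ is therefore the global maximum of $v$, and $D^2v(a)$ is invertible. Thus
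$$s=\|u\|_\infty=-2t-2\log\rho-\tau(t)$$
is a smooth change of parameter. Substituting it in (14) gives the stated expansion of $\lambda$, with nonzero amplitude. Convergence in $H_0^1$ follows from Proposition 10.

By Proposition 10 and (R), every classical solution with sufficiently large norm lies on one of these $n$ curves. The curves have distinct limits, so they are disjoint for large $s$. The unbounded component issuing from $(0,0)$ meets one of them, and hence contains it.

**Proof of Theorem 1(c).** Dots denote $t$-derivatives. The function $\dot v$ solves the linearized equation, equals $\dot\tau$ on $\partial\Omega$, and satisfies $\dot v(a)=-2$.

Let $\xi$ lie in the Dirichlet kernel of $\Delta+e^v$. Choose $c$ with $(\xi-c\dot v)(a)=0$. Since $D^2v(a)$ is invertible, we can choose $b$ with
$$\xi-c\dot v+b\cdot\nabla v=O(|x-a|^2).$$
Then $(\xi-c\dot v,b)$ solves (J). As $D_zF$ is invertible, $\xi=c\dot v$. So the kernel is nontrivial exactly when $\dot\tau=0$, and it is then spanned by $\dot v$.

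Near such a point, let $\mu(t)$ be the simple eigenvalue of $-\Delta-e^v$ passing through zero. Choose its eigenfunction $\xi(t)$ equal to $\dot v$ at that point. Green's formula gives $\mu\int\xi\dot v=-\dot\tau\int_{\partial\Omega}\xi_\nu$. Differentiating at the turning point,
$$\dot\mu\int\dot v^2=-\ddot\tau\,\dot Q .$$
By (14), at that point $\sigma\tau_1e^{\sigma t}=i\alpha+O(e^{3t/4})$, with $\alpha$ real and $|\alpha|\asymp e^{t/2}$. Hence
$$\ddot\tau\,\dot Q=\omega\alpha^2\operatorname{Im}(Q_1/\tau_1)+o(e^t),$$
which is negative by (13). Thus $\dot\mu>0$. Since $s$ increases as $t$ decreases, exactly one eigenvalue becomes negative at each turn. ∎
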